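\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Finsler metrics and holomorphic sectional curvature]{Finsler metrics, asymptotic directions,\\ and negative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a projective manifold can carry a Finsler metric of negative holomorphic curvature without carrying any Hermitian metric of non-positive holomorphic sectional curvature. The examples are random complete intersections, and they exist in every sufficiently large dimension. The Finsler metric is smooth and strongly convex, and is given explicitly in terms of the defining equations. Hermitian metrics are excluded by an integral formula on the variety of asymptotic directions.
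\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Finsler metric on a compact complex manifold $X$ is a function $F$ on the holomorphic tangent bundle, smooth and positive away from the zero section, with $F(\lambda v)=|\lambda|F(v)$ for $\lambda\in\CC$. It has \emph{negative holomorphic curvature} if there is $\epsilon>0$ such that
\begin{equation}\label{eq:neg}
\partial_\zeta\partial_{\bar\zeta}\log F(f')^2\geq\epsilon F(f')^2
\end{equation}
for every immersed holomorphic disc $f$ in $X$. When $F$ is the norm of a Hermitian metric, \eqref{eq:neg} says that the Chern connection has negative holomorphic sectional curvature. In either case $X$ is Kobayashi hyperbolic, by the Ahlfors--Schwarz lemma \cite{GR,K1}. We therefore have three conditions on $X$, each implying the next:
\begin{enumerate}
\item[(H)] $X$ has a Hermitian metric of negative holomorphic sectional curvature;
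\item[(F)] $X$ has a Finsler metric of negative holomorphic curvature;
\item[(K)] $X$ is Kobayashi hyperbolic.
\end{enumerate}

The problem of reversing these implications goes back to Kobayashi \cite{K1} and Lang \cite{La}. Demailly \cite[\S8]{De} proved that (K) does not imply (F). His argument is that \eqref{eq:neg} forces
\begin{equation}\label{eq:Demailly}
2g(\Sigma)-2\geq\epsilon'\deg f+\deg(\text{ramification divisor of }f)
\end{equation}
for all non-constant maps $f\colon\Sigma\to X$ from compact Riemann surfaces, while a hyperbolic surface may contain a curve which is too singular for this. See \cite{Di} for an exposition, and Broder and Gaussier \cite{BG} for further hyperbolic surfaces which fail (H). In the positive direction, Mohsen \cite{Moh} constructed negatively curved complete intersections of large degree and codimension. We also recall that (H) implies ampleness of the canonical bundle of a K\"ahler manifold, by work of Wu and Yau \cite{WY} and its recent extension to Hermitian metrics by Wan \cite{Wan}.

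The inequality \eqref{eq:Demailly} cannot distinguish (F) from (H), and to our knowledge it has remained open whether (F) implies (H). This is the counterpart, for holomorphic sectional curvature, of the question of Griffiths \cite{Gr} on ample vector bundles, in the Finsler formulation due to Kobayashi \cite{K2}. Our main result gives a negative answer. A Finsler metric is called \emph{strongly convex} if the real Hessian of $F^2$ along the fibres is positive definite away from zero.

\begin{theorem}\label{th:main}
For every sufficiently large $n$ there is a smooth projective complete intersection $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] $X$ has a strongly convex Finsler metric of negative holomorphic curvature.
\item[\textup{(2)}] Every Hermitian metric on $X$ has strictly positive holomorphic sectional curvature in some direction.
\end{enumerate}
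\end{theorem}

In particular, these manifolds are simply connected and hyperbolic, all their curves satisfy \eqref{eq:Demailly}, and still they fail (H).

The two parts are proved separately, for the same random manifold. Let $X_{n,c,d}\subset\PP^{n+c}$ be the common zero set of $c$ independent Kostlan polynomials of degree $d$ (see Section \ref{sec:Kostlan}). It is almost surely smooth of dimension $n$. We say that an event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\begin{theorem}\label{th:Finsler}
Let $1\leq c\leq n$ and $n^2(\log n)^5/c^2\leq d\leq n^3$. With high probability, $X_{n,c,d}$ has a strongly convex Finsler metric of negative holomorphic curvature.
\end{theorem}

The metric is the Fubini--Study norm multiplied by a factor which measures how closely a tangent line follows $X$. It is constructed in Section \ref{sec:Finsler}.

A tangent vector to $X$ is \emph{asymptotic} if the second fundamental form vanishes on it.

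\begin{theorem}\label{th:Hermitian}
Let $c=\lfloor n^{1/100}\rfloor$ and $3\leq d\leq n^2/c^{5/4}$. With high probability, every Hermitian metric on $X_{n,c,d}$ has strictly positive holomorphic sectional curvature in some asymptotic direction.
\end{theorem}

Theorem \ref{th:main} follows by taking $c=\lfloor n^{1/100}\rfloor$ and $d=\lfloor n^2/c^{3/2}\rfloor$, which lies in both ranges when $n$ is large.

To prove Theorem \ref{th:Hermitian} we integrate the curvature of an arbitrary Hermitian metric over all asymptotic vectors. Averaging the holomorphic sectional curvature is due to Berger \cite{Be}. Testing an unknown metric on a variety of distinguished tangent directions is the method of Mok's metric rigidity theorem \cite{Mok}. In our situation the variety is not preserved by parallel transport, and an error term appears which is linear in the third derivatives of the equations. For the degree used in Theorem \ref{th:main} this error is large. However, a Hermitian metric pairs it only with quadratic polynomials on each tangent space, and a random cubic term is almost orthogonal to all of these. The estimates are proved in Section \ref{sec:quadrics} and the integral formula in Section \ref{sec:Hermitian}. The argument needs $n$ to be large, and it does not decide whether (F) implies (H) for surfaces.

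\section{Hermitian curvature and Kostlan polynomials}

In this section we fix conventions and collect the elementary facts on random polynomials that we need. Throughout, $n$ is large, $N=n+c$ and $L=\log n$, with $c\leq n$ and $d\leq n^3$. The letter $K$ denotes constants independent of $n$, and $a\lesssim b$ means $a\leq KL^Kb$. Hermitian products are linear in the first variable. Homogeneous polynomials are identified with symmetric tensors, and $\|\cdot\|$ is the Hilbert--Schmidt norm.

\subsection{Curvature in an asymptotic direction}

We give $\PP^N$ the Fubini--Study metric $g$ with potential $\log(1+|z|^2)$. Let $X\subset\PP^N$ be a submanifold and $\nabla$ the Levi-Civita connection of the induced metric. The Chern curvature of a Hermitian metric $h$ on $X$ is
\[
R^h_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}h_{k\bar l}+h^{p\bar q}\,\partial_ih_{k\bar q}\,\partial_{\bar j}h_{p\bar l},
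\]
and we write $R^h(v)=R^h(v,\bar v,v,\bar v)$. For $v\in T_xX$ define the linear form
\[
\sigma_v(y)=(\nabla_{\bar v}h)(y,\bar v),\qquad y\in T_xX .
\]
For fixed $y$, it is the complex conjugate of a quadratic form in $v$.

\begin{lemma}\label{lem:curv}
If $v$ is asymptotic, then
\[
R^h(v)=-(\nabla_v\nabla_{\bar v}h)(v,\bar v)+2|v|^2h(v,\bar v)+|\sigma_v|_h^2 .
\]
\end{lemma}

\begin{proof}
In normal coordinates for the induced metric,
\[
\nabla_i\nabla_{\bar j}h_{k\bar l}=\partial_i\partial_{\bar j}h_{k\bar l}+\sum_pR^g_{i\bar jp\bar l}h_{k\bar p}.
\]
By the Gauss equation, $R^g(v,\bar v,e_p,\bar v)=2|v|^2\bar v_p$ when $v$ is asymptotic.
\end{proof}

\subsection{Kostlan polynomials}\label{sec:Kostlan}

A Kostlan polynomial of degree $d$ is a standard complex Gaussian vector in the space of symmetric $d$-tensors \cite{Ko}. Its covariance is $\la x,y\ra^d$. Let $P=(P_1,\dots,P_c)\colon\CC^{N+1}\to\CC^c$ have independent Kostlan components, so that $X=X_{n,c,d}=\{P=0\}$.

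The law of $P$ is unitarily invariant, which has two consequences. First, for an orthonormal triple $(x,v,w)$ write
\begin{equation}\label{eq:plane}
P(t_0x+t_1v+t_2w)=\sum_{j,l}\Big(\frac{d!}{(d-j-l)!\,j!\,l!}\Big)^{1/2}p_{j,l}\;t_0^{d-j-l}t_1^jt_2^l .
\end{equation}
For a fixed triple, the $p_{j,l}$ are independent standard Gaussian vectors in $\CC^c$. Second, for a unit vector $x$ and $z\in x^\perp$ write
\begin{equation}\label{eq:Taylor}
P(x+z)=P(x)+DP_x(z)+\tbinom d2^{1/2}Q_x(z,z)+\tbinom d3^{1/2}C_x(z,z,z)+\cdots .
\end{equation}
For $U\in\mathrm U(N+1)$ with columns $x,e_1,\dots,e_N$, let $Q^U$ and $C^U$ be the restrictions of $Q_x$ and $C_x$ to the span of $e_1,\dots,e_n$, regarded as tensors on $\CC^n$. For fixed $U$, their components are independent Kostlan polynomials of degrees $2$ and $3$.

\begin{lemma}\label{lem:Lip}
With high probability, all the $p_{j,l}$ and the tensors $Q_x,C_x,Q^U,C^U$ are bounded by $n^K$ and are $n^K$-Lipschitz functions of the frame.
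\end{lemma}

\begin{proof}
Let $M$ be the maximum of $|P|$ on the unit ball. Cauchy's estimate on discs of radius $1/d$ gives $|DP|\leq edM$ on the ball. Hence $M$ is at most twice the maximum over a $1/(6d)$-net of the sphere. Such a net can be chosen with at most $e^{KnL}$ points, and at each point $|P|>n/2$ has probability at most $2^ce^{-n^2/8}$. So $M\leq n$ with high probability, and then $|P\circ U-P\circ U'|\leq edn\|U-U'\|$ on the ball.

Each quantity in the statement is linear in $P\circ U$ and is bounded by $n^K$ times its maximum on the ball. For the Taylor terms this follows from Cauchy's estimate. For the $p_{j,l}$ it holds because $\sum|p_{j,l}|^2$ is $\binom{d+2}2$ times the mean square of \eqref{eq:plane} on $S^5$.
\end{proof}

We shall use Lemma \ref{lem:Lip} to pass from nets to all frames. For any fixed $K_0$, the spaces of orthonormal frames with at most three vectors have $n^{-K_0}$-nets with at most $e^{KnL}$ points, and $\mathrm U(N+1)$ has one with at most $e^{Kn^2L}$ points. For nets and for Bernstein's inequality we refer to \cite{Ve}.

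\section{Existence of negatively curved Finsler metrics}\label{sec:Finsler}

In this section we prove Theorem \ref{th:Finsler}. A point of $\PP(T\PP^N)$ is a flag $\CC x\subset\CC x+\CC v$, with $x,v$ orthonormal. In the notation of \eqref{eq:plane} we put
\[
a_j=p_{j,0},\qquad b_j=p_{j-1,1},\qquad m_j=(j+1)(d-j),
\]
with the convention that coefficients with a negative index vanish. The functions $|a_j|^2$ and $E_j=\sum_{i\leq j}|a_i|^2$ depend only on the flag, and they are smooth.

\subsection{A computation along holomorphic discs}

Let $f$ be an immersed holomorphic disc in $\PP^N$ with $|f'(0)|=1$. Its tangent lines define a holomorphic lift to $\PP(T\PP^N)$. There are an orthonormal triple $(x,v,w)$ and a number $\kappa\geq0$ such that the lift passes through the flag of $(x,v)$ at $\zeta=0$, with derivative induced by the endomorphism
\[
Y\colon\quad x\mapsto v,\quad v\mapsto\kappa w,\quad w\mapsto0 .
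\]
If $\hat f$ is a lift of $f$ to $\CC^{N+1}$, then $|f'|^2=|\hat f\wedge\hat f'|^2/|\hat f|^4$. This gives the Pl\"ucker formula
\begin{equation}\label{eq:Plucker}
\partial_\zeta\partial_{\bar\zeta}\log|f'|^2=\kappa^2-2\qquad\text{at }\zeta=0 .
\end{equation}

\begin{lemma}\label{lem:Levi}
Along the lift of $f$, at $\zeta=0$,
\begin{align*}
\partial_\zeta\partial_{\bar\zeta}E_j={}&m_j\big(|a_{j+1}|^2-|a_j|^2\big)+2\kappa\sqrt{jm_j}\,\operatorname{Re}\la b_j,a_{j+1}\ra\\
&+\kappa^2\sum_{i\leq j}i\big(|b_i|^2-|a_i|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
The left-hand side is a Levi form, so it can be computed along the holomorphic curve of flags given by $\exp(\zeta Y)$. Both $Y^*$ and $[Y,Y^*]$ preserve the initial flag. Hence this curve agrees up to $O(|\zeta|^3)$ with the one given by the unitary transformations $\exp(\zeta Y-\bar\zeta Y^*)$.

These act on the coefficients in \eqref{eq:plane} by $\exp(\zeta D-\bar\zeta D^*)$, where $D=t_0\partial_{t_1}+\kappa t_1\partial_{t_2}$, that is,
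\[
(Dp)_{j,l}=\sqrt{(j+1)(d-j-l)}\;p_{j+1,l}+\kappa\sqrt{j(l+1)}\;p_{j-1,l+1}.
\]
Taking the $(j,0)$ entries of $Dp$, $-D^*p$ and $-\frac12(DD^*+D^*D)p$, we find
\begin{align*}
\partial_\zeta a_j&=\sqrt{m_j}\,a_{j+1}+\kappa\sqrt j\,b_j,\qquad
\partial_{\bar\zeta}a_j=-\sqrt{m_{j-1}}\,a_{j-1},\\
\partial_\zeta\partial_{\bar\zeta}a_j&=-\tfrac12(m_j+m_{j-1}+j\kappa^2)a_j-\kappa\sqrt{(j-1)m_{j-1}}\,b_{j-1}.
\end{align*}
Let $\Phi_j$ be the sum of the first two terms in the statement, with $\Phi_{-1}=0$. The last formulae give
\[
\partial_\zeta\partial_{\bar\zeta}|a_j|^2=\Phi_j-\Phi_{j-1}+j\kappa^2(|b_j|^2-|a_j|^2),
\]
and the result follows by summation.
\end{proof}

\subsection{Construction of the metric}

Let $k=\lceil nL^2/c\rceil$ and $\theta=k^2/d$. Under the hypotheses of Theorem \ref{th:Finsler} we have $\theta\leq4/L$. In particular $k\leq d/2$, so $m_j\geq(j+1)d/2$ for $j\leq k$. We define a Finsler metric on $\PP^N$ by
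\begin{equation}\label{eq:F}
F(v)^2=e^{\varphi}|v|^2,\qquad\varphi=\frac8{ck}\sum_{j=0}^{k-1}\frac{k-j}{m_j}\,E_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:Finsler}]
With high probability, every orthonormal triple satisfies
\begin{equation}\label{eq:chi}
\sum_{j=1}^k|a_j|^2\geq\frac{ck}2,\qquad\sum_{j=0}^k|p_{j,l}|^2\leq2ck\quad(l=0,1,2).
\end{equation}
Indeed, for a fixed triple these inequalities, with the better constants $\frac34$ and $\frac32$, fail with probability at most $Ke^{-ck/K}\leq Ke^{-nL^2/K}$. We take a union over a net with $e^{KnL}$ points and apply Lemma \ref{lem:Lip}.

Let $f$ be a disc in $X$ with $|f'(0)|=1$. Then $a_0=P(x)=0$, and therefore
\[
\sum_{j=0}^{k-1}(k-j)\big(|a_{j+1}|^2-|a_j|^2\big)=\sum_{j=1}^k|a_j|^2 .
\]
We estimate the other two terms of Lemma \ref{lem:Levi} using $j/m_j\leq2/d$, the Cauchy--Schwarz inequality and \eqref{eq:chi}. This gives
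\[
\partial_\zeta\partial_{\bar\zeta}\varphi\geq4-32\sqrt{2\theta}\,\kappa-32\,\theta\kappa^2 .
\]
Adding \eqref{eq:Plucker}, we obtain for large $n$ and all $\kappa\geq 0$
\[
\partial_\zeta\partial_{\bar\zeta}\log F(f')^2\geq2+\kappa^2-32\sqrt{2\theta}\,\kappa-32\,\theta\kappa^2\geq1 .
\]
After rescaling the parameter, $\partial_\zeta\partial_{\bar\zeta}\log F(f')^2\geq|f'|^2$ for every immersed disc in $X$. Since $\varphi$ is bounded, this is \eqref{eq:neg}.

It remains to check convexity. Along a geodesic $v\cos t+w\sin t$ in a fibre of $\PP(T\PP^N)$ we have, at $t=0$,
\[
a_j'=\sqrt j\,b_j,\qquad a_j''=\sqrt{2j(j-1)}\,p_{j-2,2}-ja_j .
\]
By \eqref{eq:chi}, $|E_j''|\leq Kjck$ for $j\leq k$, so $|\varphi''|\leq K\theta$. Thus on each fibre $\varphi$ is within $K\theta$ of a constant in the $C^2$ norm. As $\theta\to0$, the real Hessian of $e^\varphi|v|^2$ is positive definite for large $n$.
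\end{proof}

\section{Intersections of quadrics in large dimension}\label{sec:quadrics}

The asymptotic vectors at a point of $X$ form a cone cut out by $c$ quadrics. In this section we estimate integrals over such cones. From now on $c=\lfloor n^{1/100}\rfloor$ and $\ell=n-c$.

\subsection{Moments of a complex cone}

Let $Z\subset\CC^n$ be an algebraic cone of pure dimension $\ell$. Let $\nu$ be the volume measure of its link $Z\cap S^{2n-1}$, normalised to have mass one, and let $\|\cdot\|_p$ be the norm of $L^p(\nu)$.

At a smooth point of $Z$, let $\Delta=\sum\partial_i\partial_{\bar i}$, where the sum runs over an orthonormal basis of the tangent space. If $\psi$ is smooth on $\CC^n\setminus0$ and $\psi(\lambda v)=|\lambda|^{2j}\psi(v)$, then
\begin{equation}\label{eq:Stokes}
\int\Delta\psi\,d\nu=j(j+\ell-1)\int\psi\,d\nu .
\end{equation}
To see this, put $\psi_0=\psi/|v|^{2j}$. On the link we have $\Delta\psi=\Delta\psi_0+j(j+\ell-1)\psi$, and $\int\Delta\psi_0\,d\nu=0$ by Stokes' theorem on the projective variety $\PP(Z)$ \cite{Le}.

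\begin{lemma}\label{lem:moments}
Let $p\geq1$ be an integer.
\begin{enumerate}
\item[\textup{(1)}] A homogeneous polynomial $f$ of degree $j$, scalar or vector valued, satisfies $\|f\|_{2p}\leq(jp/\ell)^{j/2}\|f\|$.
\item[\textup{(2)}] A trace-free matrix $A$ satisfies $\|\la Av,v\ra\|_{2p}\leq2(\sqrt c+2p)\|A\|/\ell$.
\item[\textup{(3)}] If $\pi$ is an orthogonal projection of rank $r$, and $p\geq2$ satisfies $c+2p\leq r/2$, then $\big\||\pi v|^{-2}\big\|_p\leq2n/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:Stokes},
\begin{equation}\label{eq:grad}
j(j+\ell-1)\int|f|^2d\nu=\int\big|df|_{TZ}\big|^2d\nu\leq\sum_{i=1}^n\int|\partial_if|^2d\nu .
\end{equation}
Since $\sum_i\|\partial_if\|^2=j^2\|f\|^2$, induction gives $\|f\|_2^2\leq j!\,\ell^{-j}\|f\|^2$. For scalar $f$ we apply this to $f^p$ and use $\|f^p\|\leq\|f\|^p$. The vector valued case follows from the triangle inequality in $L^p$ for $\sum_a|f_a|^2$.

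(2) Suppose first that $A$ is Hermitian, and put $\psi=\la Av,v\ra$. The trace of $A$ on $TZ$ is minus its trace on the normal space, so $|\Delta\psi|\leq\sqrt c\,\|A\|$. Applying \eqref{eq:Stokes} to $\psi^{2p}$, followed by H\"older's inequality and (1), we get
\[
\ell\|\psi\|_{2p}^2\leq\sqrt c\,\|A\|\,\|\psi\|_{2p}+2p\|Av\|_{2p}^2\leq\sqrt c\,\|A\|\,\|\psi\|_{2p}+2p^2\|A\|^2/\ell .
\]
Hence $\|\psi\|_{2p}\leq(\sqrt c+2p)\|A\|/\ell$. In general we split $A$ into its Hermitian and skew-Hermitian parts.

(3) Let $\psi=|\pi v|^2+\delta|v|^2$ with $0<\delta<1$. Then $\Delta\psi\geq r-c$ and $|\partial\psi|^2\leq2\psi$. Applying \eqref{eq:Stokes} to $\psi^{1-p}$ gives
\[
(r-c-2p)\int\psi^{-p}d\nu\leq n\int\psi^{1-p}d\nu .
\]
We conclude by H\"older's inequality, letting $\delta\to0$.
\end{proof}

\subsection{Regular systems of quadrics}

\begin{definition}\label{def:regular}
A system $Q=(Q_1,\dots,Q_c)$ of symmetric bilinear forms on $\CC^n$ is \emph{regular} if, for all vectors $v,y$ and all indices $a,b$,
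\[
|Q(v,y)|\leq L\sqrt n\,|v||y|,\qquad\big|\la Q_a,Q_b\ra-\tfrac12n^2\delta_{ab}\big|\leq L^2n^{3/2}.
\]
\end{definition}

For a regular system let $Z=\{v:Q(v,v)=0\}$. We regard $Q(v,\cdot)$ as a linear map $\CC^n\to\CC^c$ and define
\[
G(v)=Q(v,\cdot)\,Q(v,\cdot)^*,\qquad\rho(v)=\det(2G(v)/n)^{1/2}.
\]
Where $G$ is invertible, let $u_1,\dots,u_c$ be the columns of $Q(v,\cdot)^*G^{-1}$. For $v\in Z$ they are the normal vectors to $Z$ with $Q_b(v,u_a)=\delta_{ab}$. Finally we set
\begin{equation}\label{eq:gamma}
\gamma_b=u_b+\frac12\sum_aQ_a(u_a,u_b)\,v .
\end{equation}

\begin{lemma}\label{lem:regular}
Let $Q$ be regular. Then $Z$ has pure dimension $\ell$, and $G$ is invertible almost everywhere on $Z$. Moreover, uniformly in $Q$ and in the unit vector $e\in\CC^n$:
\begin{enumerate}
\item[\textup{(1)}] the operator norm of $G^{-1}$ satisfies $\big\||G^{-1}|_{\rm op}\big\|_p\lesssim1/n$ for each fixed $p$;
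\item[\textup{(2)}] $\|\rho-1\|_4\to0$ as $n\to\infty$;
\item[\textup{(3)}] $\int|\la v,e\ra|^2\rho\,d\nu\geq1/(2n)$, and $\int|S(v,v)|^2\rho\,d\nu\geq\|S\|^2/n^2$ for every symmetric form $S$ orthogonal to $Q_1,\dots,Q_c$;
\item[\textup{(4)}] $\big\|(\sum_b|\la\gamma_b,e\ra|^2)^{1/2}\big\|_4\lesssim\sqrt c/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $\alpha\in\CC^c$, the form $Q_\alpha=\sum\alpha_aQ_a$ has $\|Q_\alpha\|^2\geq0.45n^2$ and operator norm at most $L\sqrt n$. So at least $r=\lceil n/(5L^2)\rceil$ of its singular values are at least $\sqrt n/2$. Thus there is an orthogonal projection $\pi_\alpha$ of rank $r$ with
\[
|Q_\alpha(v,\cdot)|\geq\tfrac12\sqrt n\,|\pi_\alpha v| .
\]
The set $\{\det G=0\}=\bigcup_\alpha\ker Q_\alpha$ has dimension at most $c-1+n-r<\ell$, whereas every component of $Z$ has dimension at least $\ell$. This proves the first assertion, and shows that $Z$ is generically reduced, of degree $2^c$.

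(1) Let $0<t\leq L^{-4}$, and take a $t/L$-net of the unit sphere of $\CC^c$ with at most $(3L/t)^{2c}$ points. If $|v|=1$ and $G(v)$ has an eigenvalue at most $t^2n$, then $|\pi_\alpha v|\leq4t$ for some $\alpha$ in the net. By Lemma \ref{lem:moments}(3) with exponent $s=\lfloor\sqrt n\rfloor$, the set of such $v$ has measure at most
\[
(3L/t)^{2c}(160L^2t^2)^s\leq t^{s-4c}.\]
Integrating this tail bound gives (1).

(2) We have $G_{ab}=\la Q_b^*Q_av,v\ra$, and $\|Q_b^*Q_a\|\leq L^2n^{3/2}$. Apply Lemma \ref{lem:moments}(2) to the trace-free part, with $p=\lfloor n^{1/4}\rfloor$. Outside a set of measure $c^2e^{-2p}$, all entries of $2G/n-\mathrm{Id}$ are at most $KL^2n^{-1/4}$, and then $|\rho-1|\leq Kc^2L^2n^{-1/4}$. Everywhere on the link we have $\rho\leq(2L^2)^{c/2}$. Since $(2L^2)^{2c}c^2e^{-2p}\to0$, we obtain (2).

(3) The normal component of $e$ has square norm at most $|G^{-1}|_{\rm op}|Q(v,e)|^2$. By Lemma \ref{lem:moments}(1),
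\begin{equation}\label{eq:Qve}
\|Q(v,e)\|_p\lesssim\sqrt c\qquad\text{for each fixed }p .
\end{equation}
So the mean square of this normal component is $\lesssim c/n$. The equality in \eqref{eq:grad} now gives
\begin{equation}\label{eq:second}
\int|\la v,e\ra|^2d\nu=(1+o(1))/n .
\end{equation}
In particular $\int|S(v,\cdot)|^2d\nu=(1+o(1))\|S\|^2/n$.

The conormal component of $S(v,\cdot)$ has square norm at most $|G^{-1}|_{\rm op}\sum_a|\la Q_a^*Sv,v\ra|^2$. The matrices $Q_a^*S$ are trace-free, of norm at most $L\sqrt n\,\|S\|$. By Lemma \ref{lem:moments}(2) and part (1), the mean square of this component is $\lesssim c^2\|S\|^2/n^2$. Using the equality in \eqref{eq:grad} again,
\[
\int|S(v,v)|^2d\nu=(2+o(1))\|S\|^2/n^2 .
\]
Inserting $\rho$ in this integral or in \eqref{eq:second} changes it by a factor $1+o(1)$. This follows from (2) and the $L^4$ bounds in Lemma \ref{lem:moments}(1).

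(4) We have $\sum_b|\la u_b,e\ra|^2=|G^{-1}Q(v,e)|^2$, so the first term of \eqref{eq:gamma} satisfies the bound by (1) and \eqref{eq:Qve}.

Next, $Q_a(u_a,u_b)$ is a sum of $c^2$ terms. Each is a product of two entries of $G^{-1}$ with the conjugate of a quadratic form in $v$, whose matrix $Q_{a'}\overline{Q_a}Q_{b'}$ has norm at most $L^3n^2$. By (1) and Lemma \ref{lem:moments}(1), $\|Q_a(u_a,u_b)\|_8\lesssim c^2/n$. The second term of \eqref{eq:gamma} therefore contributes $\lesssim c^{7/2}n^{-3/2}\leq\sqrt c/n$.
\end{proof}

\subsection{The cubic term}

Let $Q$ be regular. Given a system $C=(C_1,\dots,C_c)$ of cubic forms, a symmetric form $S$ and a vector $e$, define
\begin{equation}\label{eq:Lambda}
\Lambda_Q(C,S,e)=\int\overline{S(v,v)}\;\sum_bC_b(v,v,v)\la\gamma_b,e\ra\;\rho\,d\nu .
\end{equation}

\begin{lemma}\label{lem:Lambda}
Let $\|C\|=\|S\|=|e|=1$. Then $|\Lambda_Q(C,S,e)|\lesssim\sqrt c\,n^{-7/2}$. Along any segment of regular systems, $\Lambda_Q(C,S,e)$ is an $n^K$-Lipschitz function of $Q$.
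\end{lemma}

\begin{proof}
By Lemmas \ref{lem:moments} and \ref{lem:regular}, the $L^4$ norms of $S(v,v)$, $C(v,v,v)$, $(\la\gamma_b,e\ra)_b$ and $\rho$ are $\lesssim n^{-1}$, $n^{-3/2}$, $\sqrt c/n$ and $1$, respectively. H\"older's inequality gives the first claim.

Let $Q^t$ be a segment of regular systems with $\|\dot Q\|=1$. Where $G$ is invertible, the link moves in the sphere with normal velocity
\[
\dot v=-\tfrac12\sum_a\dot Q_a(v,v)u_a .
\]
The link of a complex cone is minimal, so this motion preserves its volume element. Its total volume is fixed by the degree $2^c$. Hence
\begin{equation}\label{eq:variation}
\frac d{dt}\int\psi\,d\nu=\int(\partial_t\psi+d\psi(\dot v))\,d\nu
\end{equation}
for smooth functions $\psi(t,v)$ supported in $\{\det G>0\}$.

Now let $\psi$ be the integrand of \eqref{eq:Lambda}. The functions $\psi$, $\partial_t\psi+d\psi(\dot v)$ and $\psi\,(\partial_t+\dot v)\log\det G$ are all bounded by $n^K\rho\,(1+|G^{-1}|_{\rm op})^K$. By Lemma \ref{lem:regular}, this bound has integral at most $n^K$, after increasing $K$.

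Take a smooth function $\chi$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Apply \eqref{eq:variation} to $\chi(\det G/\tau)\psi$, integrate in $t$ and let $\tau\to0$. The term in which $\chi$ is differentiated tends to zero by dominated convergence, and the second claim follows.
\end{proof}

The next statement improves by a factor $\sqrt c\,n^{-1}\cdot n^{1/2}$ or better on what Lemma \ref{lem:Lambda} would give for $C=C^U$, whose norm is of order $\sqrt c\,n^{3/2}$. The gain comes from the independence of $C^U$ and $Q^U$.

\begin{proposition}\label{prop:random}
With high probability, for every $U\in\mathrm U(N+1)$ the system $Q^U$ is regular, and
\[
|\Lambda_{Q^U}(C^U,S,e)|\lesssim\sqrt c\,n^{-5/2}\|S\|\,|e|\qquad\text{for all }S,e .
\]
\end{proposition}

\begin{proof}
We first show that, with high probability, every $Q^U$ satisfies Definition \ref{def:regular} with both bounds halved.

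For a fixed orthonormal pair $(x,v)$, the event $|Q_x(v,v)|>L\sqrt n/4$ has probability at most $2^ce^{-nL^2/32}$. By a net and Lemma \ref{lem:Lip}, $|Q_x(v,v)|\leq L\sqrt n/2$ for all such pairs. The operator norm of a complex symmetric bilinear form is its maximum on the diagonal of the unit sphere, so we obtain the first bound.

For fixed $x$, the product $\la(Q_x)_a,(Q_x)_b\ra$ is a sum of $N(N+1)/2$ independent products of Gaussians. By Bernstein's inequality, it differs from $\delta_{ab}N(N+1)/2$ by more than $Ln^{3/2}$ with probability at most $Ke^{-nL^2/K}$. We take a union over a net in $x$. Passing from $Q_x$ to $Q^U$ deletes $c$ rows and $c$ columns, which changes the product by at most $2cnL^2$. This gives the second bound.

Now fix $U$ and unit vectors $S,e$, and condition on a regular value of $Q^U$. Since $C^U$ is a standard Gaussian vector independent of $Q^U$, the variable $\Lambda_{Q^U}(C^U,S,e)$ is a centred complex Gaussian. Its standard deviation is the norm of the functional $\Lambda_{Q^U}(\cdot,S,e)$, which is $\lesssim\sqrt c\,n^{-7/2}$ by Lemma \ref{lem:Lambda}. It exceeds $nL$ times its standard deviation with probability at most $e^{-n^2L^2}$.

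We take a union over $\frac14$-nets for $S$ and $e$ and an $n^{-K_0}$-net for $U$, which together have at most $e^{Kn^2L}$ points. As $\Lambda$ is antilinear in $S$ and in $e$, the required bound holds for all $S,e$ and all $U$ in the net.

Finally let $U'$ be within $n^{-K_0}$ of a point $U$ of the net, where $K_0$ is a large constant. By Lemma \ref{lem:Lip} and the first part of the proof, the segment from $Q^U$ to $Q^{U'}$ consists of regular systems. Lemmas \ref{lem:Lip} and \ref{lem:Lambda} then show that, for unit $S$ and $e$, the value of $\Lambda$ changes by at most $n^{-3}$.
\end{proof}

\section{Asymptotic directions and Hermitian metrics}\label{sec:Hermitian}

In this section we prove Theorem \ref{th:Hermitian}. We fix $P$ such that $X$ is smooth and the conclusion of Proposition \ref{prop:random} holds.

For a unit vector $x$ with $P(x)=0$, we identify $T_{[x]}X$ isometrically with $x^\perp\cap\ker DP_x$, and we write $Q,C$ for the restrictions of $Q_x,C_x$ to this space. They are of the form $Q^U,C^U$ for a suitable $U$, so Section \ref{sec:quadrics} applies at every point of $X$. The cone $Z_x=\{Q(v,v)=0\}$ consists of the asymptotic vectors at $[x]$.

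\subsection{An integral formula}

Let $\mathcal Z\subset TX$ be the complex manifold of asymptotic vectors $v$ for which $G(v)$ is invertible. It submerses onto $X$. With $J(x)=\det(DP_x\,DP_x^*)$, we equip it with the measure
\begin{equation}\label{eq:mu}
d\mu=J^{-1/2}(\det G)^{1/2}\,e^{-|v|^2}\,d\vol_{Z_x}\,d\vol_X .
\end{equation}
Let $\xi$ be the vector field of type $(1,0)$ on $\mathcal Z$ whose horizontal part at $v$ is $v$, and whose vertical part $w$ is orthogonal to $Z_x$. Its divergence is defined by $\int\xi(\psi)\,d\mu=-\int\psi\dv\xi\,d\mu$ for compactly supported $\psi$.

\begin{lemma}\label{lem:div}
We have
\[
w=-\tfrac12\sqrt{3(d-2)}\sum_bC_b(v,v,v)\,u_b,\qquad\dv\xi=\tfrac12\sum_aQ_a(u_a,w).
\]
\end{lemma}

\begin{proof}
Fix $x$ and use the affine coordinates $z\mapsto[x+z]$, $z\in x^\perp\cong\CC^N$. We write $P$ also for the polynomial $P(x+z)$. In the induced coordinates $(z,v)$ on $T\PP^N$, the manifold $\mathcal Z$ is cut out by
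\[
f_0=P(z),\qquad f_1=DP_z(v),\qquad f_2=D^2P_z(v,v).
\]
For $(z,v)$ near a point of $\mathcal Z$ over $z=0$, consider the surjective map
\[
A\colon\CC^N\to\CC^c\oplus\CC^c,\qquad A(y)=\big(DP_z(y),\,D^2P_z(v,y)\big).
\]
Let $A^\dagger=A^*(AA^*)^{-1}$, where the adjoint is taken for the Fubini--Study metric at $z$. Let $\tilde u_a=A^\dagger(0,\varepsilon_a)$, where $(\varepsilon_a)$ is the standard basis of $\CC^c$.

For an asymptotic vector, the horizontal lifts for $X$ and for $\PP^N$ agree. Hence $\xi$ is the restriction of
\[
\xi=v\cdot\partial_z+(\lambda v+w)\cdot\partial_v,\qquad\lambda=\frac{2\la v,z\ra}{1+|z|^2},\qquad w=-\frac12\sum_bD^3P_b(v,v,v)\,\tilde u_b .
\]
Indeed, $w\perp\ker A$ and
\begin{equation}\label{eq:triangular}
\xi f_0=f_1,\qquad\xi f_1=f_2+\lambda f_1,\qquad\xi f_2=2\lambda f_2 .
\end{equation}
At $z=0$ we have $D^2P=\sqrt{2d(d-1)}\,Q_x$ and $D^3P=\sqrt{6d(d-1)(d-2)}\,C_x$ by \eqref{eq:Taylor}. This gives the formula for $w$.

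The Fubini--Study metric, and the metric on $\mathcal O(d)$, are Euclidean up to $O(|z|^2)$. On $\mathcal Z$, the determinant $\mathcal G=\det(AA^*)$ is therefore a constant multiple of $J\det G$, up to a factor $1+O(|z|^2)$. By the coarea formula, and up to a constant,
\[
d\mu=(1+O(|z|^2))\;\mathcal G^{3/2}\,e^{-|v|^2}\,\delta(f_0,f_1,f_2)\,dz\,dv ,
\]
where $\delta$ is the Dirac mass on $\CC^{3c}$ and $dz\,dv$ is Lebesgue measure.

Along $z=0$, the matrix of \eqref{eq:triangular} has trace zero, so the Dirac factor does not contribute to the divergence. Neither does the Gaussian, because $\xi|v|^2=\la w,v\ra=0$. Thus, at $z=0$,
\[
\dv\xi=\sum_i\frac{\partial w_i}{\partial v_i}+\frac32\,\xi\log\mathcal G .
\]
Put
\[
I_1=\sum_aD^3P_a(v,v,\tilde u_a),\qquad I_2=\sum_aD^2P_a(w,\tilde u_a).
\]
Since $A$ is holomorphic, a $(1,0)$-derivative $\partial$ at $z=0$ satisfies $\partial A^\dagger=-A^\dagger(\partial A)A^\dagger$ and $\partial\log\mathcal G=\tr((\partial A)A^\dagger)$. The first identity gives
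\[
\sum_i\frac{\partial(\tilde u_b)_i}{\partial v_i}=-\sum_aD^2P_a(\tilde u_a,\tilde u_b),
\qquad\text{so}\qquad
\sum_i\frac{\partial w_i}{\partial v_i}=-\frac32I_1-I_2 .
\]
For the second, we have
\[
(\xi A)(y)=\big(D^2P(v,y),\;D^3P(v,v,y)+D^2P(w,y)\big).
\]
The first component does not contribute to the trace, because $D^2P(v,A^\dagger(\varepsilon_a,0))=0$. Hence $\xi\log\mathcal G=I_1+I_2$, and $\dv\xi=\frac12I_2=\frac12\sum_aQ_a(u_a,w)$.
\end{proof}

\begin{remark}
The exponents in \eqref{eq:mu} are chosen so that $I_1$ cancels. As a result, the cubic form enters only through its values $C(v,v,v)$. Also, no inverse of $DP$ survives in the formula, so we need no quantitative information on the distance from $P$ to the discriminant.
\end{remark}

In view of Lemma \ref{lem:div} and \eqref{eq:gamma}, we set
\begin{equation}\label{eq:y}
y(v)=w+(\dv\xi)\,v=-\tfrac12\sqrt{3(d-2)}\sum_bC_b(v,v,v)\,\gamma_b .
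\end{equation}

\begin{proposition}\label{prop:formula}
For every Hermitian metric $h$ on $X$,
\[
\int_{\mathcal Z}R^h(v)\,d\mu=\int_{\mathcal Z}\Big(2|v|^2h(v,\bar v)+|\sigma_v|_h^2+\operatorname{Re}\sigma_v(y(v))\Big)d\mu .
\]
\end{proposition}

\begin{proof}
Let $\psi=\sigma_v(v)=(\nabla_{\bar v}h)(v,\bar v)$. Then
\[
\dv(\psi\xi)=\xi(\psi)+\psi\dv\xi=(\nabla_v\nabla_{\bar v}h)(v,\bar v)+\sigma_v(y(v)).
\]
By Lemma \ref{lem:curv}, it suffices to show that this has integral zero.

The functions $\dv(\psi\xi)$ and $\psi\,\xi\log\det G$ are homogeneous of degree $4$ in $v$. On the unit sphere bundle they are bounded by a constant, depending on $P$ and $h$, times a fixed power of $1+|G^{-1}|_{\rm op}$. By Lemma \ref{lem:regular}(1) they are $\mu$-integrable.

With $\chi$ as in the proof of Lemma \ref{lem:Lambda}, the vector field
\[
\chi(\det G/\tau)\,\big(1-\chi(\tau|v|^2)\big)\,\psi\,\xi
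\]
has compact support in $\mathcal Z$, so its divergence has integral zero. Since $\xi|v|^2=0$, the claim follows by dominated convergence as $\tau\to0$.
\end{proof}

\subsection{Non-existence of Hermitian metrics}

\begin{proof}[Proof of Theorem \ref{th:Hermitian}]
Let $h$ be a Hermitian metric on $X$. We show that the right-hand side of Proposition \ref{prop:formula} is positive. Its integrand is homogeneous of degree $4$ in $v$. So it is enough to prove that, at each point of $X$, the integral against $\rho\,d\nu$ over the link of $Z_x$ is positive.

Choose an orthonormal basis $e_1,\dots,e_n$ of the tangent space which diagonalises $h$, with eigenvalues $h_i>0$. There are symmetric forms $S_i$ such that $\sigma_v(e_i)=h_i\overline{S_i(v,v)}$. The integral in question equals
\begin{equation}\label{eq:sum}
\sum_ih_i\int\Big(2|\la v,e_i\ra|^2+|S_i(v,v)|^2+\operatorname{Re}\big(\overline{S_i(v,v)}\,\la y(v),e_i\ra\big)\Big)\rho\,d\nu .
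\end{equation}
The forms $Q_a$ vanish on $Z_x$, so we may replace $S_i$ by its component orthogonal to $Q_1,\dots,Q_c$.

By Lemma \ref{lem:regular}(3), the first two terms of the $i$th integral add up to at least
\[
\frac1n+\frac{\|S_i\|^2}{n^2}\;\geq\;2n^{-3/2}\|S_i\| ,
\]
and this lower bound is strictly positive. By \eqref{eq:y} and Proposition \ref{prop:random}, the absolute value of the third term is at most
\[
\sqrt d\;|\Lambda_Q(C,S_i,e_i)|\lesssim\sqrt{dc}\;n^{-5/2}\|S_i\|\leq c^{-1/8}n^{-3/2}\|S_i\| ,
\]
where we used $d\leq n^2/c^{5/4}$. Since $c^{1/8}$ grows faster than any power of $\log n$, for large $n$ the third term is at most half of $1/n+\|S_i\|^2/n^2$. The threshold for $n$ does not depend on $h$ or on the point.

Hence every summand of \eqref{eq:sum} is positive, and $\int_{\mathcal Z}R^h(v)\,d\mu>0$. In particular, $R^h(v)>0$ for some asymptotic vector $v$.
\end{proof}

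Together with Theorem \ref{th:Finsler}, this completes the proof of Theorem \ref{th:main}.

\end{document}
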